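\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gb}{\mathfrak b}
\newcommand{\BB}{\mathbf B}
\newcommand{\yy}{\mathbf y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rhob}{\bar\rho}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{definition}[subsection]{Definition}

\title[The closure of the crystalline representations]{On the $p$-adic closure of the crystalline representations of $\mathrm{Gal}(\overline{\Q}_p/\Q_p)$}
\author{Claude}
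\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be the framed deformation ring of a mod $p$ representation of $\mathrm{Gal}(\overline\Q_p/\Q_p)$ of any dimension $d$. We show that an element of $R$ which is divisible by $p^n$ at every crystalline point lies in the $\lfloor\theta n\rfloor$-th power of the maximal ideal, with $\theta>0$ independent of $n$. This is a quantitative form, with the optimal rate, of the Zariski density theorems of Chenevier and B\"ockle--Iyengar--Pa\v sk\=unas. In Chenevier's setting it holds without enlarging the coefficient field.

The proof rests on a study of the closure of the crystalline points for the $p$-adic topology. This closure contains a compact set which spreads uniformly in all directions and at all scales. For $d=2$ and coefficients in $\Q_p$ it has positive Haar measure. On the other hand it is nowhere dense for every $d\geq2$, even among the points with Sen weights in $\Z_p$.
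\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $p$ is any prime and
$$\rhob:G_{\Qp}=\mathrm{Gal}(\overline\Q_p/\Qp)\longrightarrow \GL_d(\F_q)$$
is a continuous representation in characteristic $p$. We write $R$ for its framed deformation ring over $W=W(\F_q)$, and $X$ for the associated rigid space over $F=W[1/p]$. For $L/F$ finite, put $R_L=R\otimes_W\OO_L$ and let $\gm$ be its maximal ideal. The set $X(L)$ of lifts of $\rhob$ to $\GL_d(\OO_L)$ is given its $p$-adic topology. A crystalline point is \emph{regular} if its Hodge--Tate weights are distinct.

Suppose first that $\rhob$ is absolutely irreducible and $\rhob\not\simeq\rhob(1)$. Chenevier \cite[Th\'eor\`eme A]{Ch} proved that, for some extension $L/F$ of degree at most $d^2$, the crystalline points of $X(L)$ are Zariski dense and accumulate at one another. The case $d=2$ is due to Colmez \cite{Co} and Kisin \cite{Ki}. After work of Nakamura \cite{Na}, Iyengar \cite{Iy} and Emerton--Gee \cite{EG}, Zariski density was proved for all $\rhob$, and all $p$-adic base fields, by B\"ockle, Iyengar and Pa\v sk\=unas \cite{BIP2}. See \cite{Ao,CMQ} for other reductive groups. These theorems allow one to check an identity at crystalline points only. Our main result does the same for congruences.

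\medskip
\noindent{\bf Theorem A.} {\it Let $L/F$ be a finite extension such that every irreducible component of $\operatorname{Spec}R_L[1/p]$ has a crystalline $L$-point. Let $U\subset X(L)$ be an open set containing such a point of each component, for instance $U=X(L)$. There is $\theta>0$ such that, for all $f\in R_L$ and $n\geq0$,
$$f(x)\equiv0\bmod p^n\ \text{ for all regular crystalline }x\in U\quad\Longrightarrow\quad f\in\gm^{\lfloor\theta n\rfloor}.$$
Such a field $L$ exists for every $\rhob$. If $\rhob$ is absolutely irreducible and $\rhob\not\simeq\rhob(1)$, one can take $L=F$.}
\medskip

By Chevalley's lemma, Zariski density in $\operatorname{Spec}R_L$ is equivalent to the same implication with $\theta n$ replaced by some function tending to infinity. The linear rate is the best possible, as $f=p^n$ shows. The existence of $L$ for general $\rhob$ is taken from \cite{BIP2}. We also obtain the accumulation property over any $L$, so that Chenevier's theorem holds with $L=F$.

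The earlier proofs use the infinite fern of Gouv\^ea and Mazur \cite{GM}. They do not control the size of its leaves as the weights grow, and they give no rate. Theorem A is really a statement about the size of
$$\cC(L)=\text{the closure in $X(L)$ of the set of crystalline points.}$$
We call a compact subset of a $p$-adic manifold \emph{diffuse} if, around each of its points and at every small scale, it is uniformly far from lying in a hyperplane (Definition~\ref{defdiffuse}).

\medskip
\noindent{\bf Theorem B.} {\it Let $L/F$ be finite and let $U$ be an open neighbourhood of a crystalline point in $X(L)$. Then $U\cap\cC(L)$ contains a diffuse subset of the smooth locus of $X(L)$. If $d=2$ and $L=\Qp$, it contains a subset of that locus of positive measure.}
\medskip

One would then hope for density in the $p$-adic topology, at least locally. The evident constraint is that $\cC(L)$ lies in the closed set $X(L)_{\Z_p}$ of points whose Sen weights are in $\Z_p$. For $L=\Qp$ this is no condition at all near a regular crystalline point. Nevertheless the hope is false.

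\medskip
\noindent{\bf Theorem C.} {\it If $d\geq2$, then $\cC(L)$ is nowhere dense in $X(L)_{\Z_p}$.}
\medskip

For example, let $p\geq5$ and let $\rhob:G_\Qp\to\GL_2(\F_p)$ be absolutely irreducible, so that $X(\Qp)\simeq(p\Z_p)^8$. Among the lifts of $\rhob$ to $\GL_2(\Z/p^n)$, consider the proportion which come from a crystalline representation over $\Z_p$. As $n\to\infty$ it tends to the normalised measure of $\cC(\Qp)$, which is \emph{strictly between $0$ and $1$}. Other questions on crystalline deformation spaces in large weight, for $d=2$, are studied in \cite{BBL}.

We replace the trianguline families by Fuchsian systems
$$\frac{dY}{dz}=\Big(\frac Az+\frac B{z-1}\Big)Y,\qquad A+B=p\,\Phi A\Phi^{-1},$$
where $A,B$ are $p$-adically small and $\Phi$ is close to the Frobenius of a given crystalline representation. Substituting $z=[p^\flat]/p$ turns such a system into a deformation of that representation, subject to a small divisor condition. The deformation is crystalline when the solutions of the system are rational functions (\S\ref{secgalois}). The main work is to produce enough systems with rational solutions, with estimates uniform in their exponents. We do this by inserting the base $p$ digits of the exponents one at a time, using Schlesinger transformations (\S\S\ref{secfuchs}--\ref{secZ}).

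Several ideas come from elsewhere. The description of crystalline representations by connections with apparent singularities is due to Berger \cite{Be} and Kisin \cite{Ki2}, and logarithmic connections on the line appear in the local models of \cite{LLLM}. Schlesinger transformations are classical \cite{JM}. The systems $s_w$ below are the logarithmic differentials of the minors of Fock and Goncharov \cite{FG}. Lemma~\ref{smalldiv} is a uniform version of a theorem of Clark \cite{Cl}. Diffuse sets are those of \cite{BFKRW}, and Lemma~\ref{remez} is modelled on Logunov's simplex lemma \cite{Lo}. The obstruction behind Theorem C is that $p$-adic exponents lie in $\Z_p$, as in \cite{CM}.

\tableofcontents

\section{Fuchsian systems with rational solutions}\label{secfuchs}

In \S\S\ref{secfuchs}--\ref{secZ}, $L$ is any finite extension of $\Qp$, with ring of integers $\OO$ and uniformiser $\varpi$. We normalise $|p|=1/p$.

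\subsection{Systems and triples of flags}

A \emph{system} is a pair $\xi=(A,B)\in M_d(L)^2$, identified with the equation displayed above. We put $C=A+B$. The system is \emph{rational} if it has a solution $Y\in\GL_d(L(z))$. Such a $Y$ is regular and invertible outside $0,1,\infty$. In the parameters $x_0=z$, $x_1=1-z$, $x_\infty=1/z$ the equation reads
$$x_j\frac{dY}{dx_j}=\Big(A_j-B_j\frac{x_j}{1-x_j}\Big)Y,$$
where $(A_j,B_j)$ is $(A,B)$, $(B,A)$, $(-C,B)$ for $j=0,1,\infty$. Let $P_j=\sum_kP_{j,k}x_j^k$ with $P_{j,0}=1$. Then $P_j^{-1}Y$ satisfies the equation with constant matrix $A_j$ if and only if
\begin{equation}\label{rec}
(k-\ad A_j)P_{j,k}=-B_j(P_{j,0}+\dots+P_{j,k-1})\qquad(k\geq1).
\end{equation}
If \eqref{rec} holds only for $k\leq n$, the new matrix is $A_j+O(x_j^{n+1})$.

\begin{lemma}\label{lattice}
An $L[[x]]$-lattice of $L((x))^d$ stable under $x\,d/dx$ has the form $Ux^{-\kappa}L[[x]]^d$, with $U\in\GL_d(L)$ and $\kappa$ a diagonal integer matrix. If $\xi$ is rational, each $A_j$ is diagonalisable with integer eigenvalues, and $Y=P_jx_j^{A_j}Y_j$ with $Y_j\in\GL_d(L)$ and $P_j$ a solution of \eqref{rec}.
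\end{lemma}

\begin{proof}
The lattice lies between $x^NL[[x]]^d$ and $x^{-N}L[[x]]^d$ for some $N$. The eigenspaces of $x\,d/dx$ on the quotient are the $x^iL^d$, so the lattice is graded. This is the first claim. Apply it to $Y^{-1}L[[x_j]]^d$ to get the second.
\end{proof}

Let $h=(h_0,h_1,h_\infty)$ be a triple of complete flags in $L^d$, with $h_j^i$ the member of dimension $i$. Let $\cH(h)$ be the space of systems such that $A_j$ preserves $h_j$ for each $j$. The \emph{exponents} of $\xi\in\cH(h)$ are the vectors $\alpha,\beta,\gamma\in L^d$ whose $i$-th entries are the eigenvalues of $A$ on $h_0^i/h_0^{i-1}$, of $B$ on $h_1^i/h_1^{i-1}$, and of $C$ on $h_\infty^{d+1-i}/h_\infty^{d-i}$. Put
$$\cH^0(h)=\{\xi\in\cH(h):\gamma=p\alpha\}.$$

Let $w=(a,b,c)$ be non-negative integers with sum $d$. If
\begin{equation}\label{dec}
L^d=h_0^a\oplus h_1^b\oplus h_\infty^c,
\end{equation}
we write $e_0,e_1,e_\infty$ for the three projectors. Each $e_j$ preserves $h_j$, so $s_w(h)=(e_0,e_1)$ lies in $\cH(h)$. Its exponents are $(\omega_a,\omega_b,\omega_{a+b})$, where $\omega_i=(1,\dots,1,0,\dots,0)$ has $i$ ones.

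We say that $h$ is \emph{generic} if for every $w$ the decomposition \eqref{dec} holds, and moreover:
\begin{itemize}
\item[($*$)] if $A$, $B$, $C$ preserve the partial flags formed respectively by $\{h_0^a,h_0^{a+b}\}$, $\{h_1^a,h_1^b,h_1^c\}$, $\{h_\infty^c,h_\infty^{b+c}\}$, and vanish on their graded pieces, then $\xi=0$.
\end{itemize}
For $1\leq a+b\leq d-1$ and $c=d-a-b$ put
$$w_1=(a+b,c,0),\qquad w_2=(a,b,c),\qquad w_3=(0,a,b+c),$$
$$v_{a,b}=s_{w_1}+p\,s_{w_2}+p^2s_{w_3}-(0,1).$$
Put also $v_{0,0}=(1,p-1)$. For $(a,b)\neq(0,0)$ the exponents of $v_{a,b}$ are
\begin{equation}\label{expv}
\alpha=\omega_{a+b}+p\omega_a,\qquad\beta=\omega_c+p\omega_b+p^2\omega_a-\omega_d,\qquad\gamma=p\alpha .
\end{equation}

\begin{lemma}\label{basis}
The generic triples form a non-empty Zariski open set. For $h$ generic, the $v_{a,b}(h)$ with $a+b\leq d-1$ form a basis of $\cH^0(h)$.
\end{lemma}

\begin{proof}
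All the conditions are open, so we need only show that ($*$) can be satisfied for a given $w$. Take $h_0,h_\infty$ opposite. They split $L^d$ into blocks of dimensions $a,b,c$. In ($*$), $A$ is strictly block upper triangular and $C$ is strictly block lower triangular. Hence $B=C-A$ is orthogonal, for the trace form, to the Lie algebra of $\GL_a\times\GL_b\times\GL_c$. It is also orthogonal to the Lie algebra of the stabiliser of $\{h_1^a,h_1^b,h_1^c\}$. So $B=0$, and then $A=C=0$, provided this partial flag has an open orbit under $\GL_a\times\GL_b\times\GL_c$.

In a general partial flag, the largest member is the graph of two maps from the largest block to the other two, and the smaller members correspond to two nested subspaces of that block. This is a representation of a quiver of type $D_5$. By Gabriel's theorem \cite{Ga} there are finitely many of these in a given dimension, so there is an open orbit.

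Let $h$ be generic. As $h_0$ and $h_1$ are opposite, $\dim\cH(h)=d(d+3)/2$. This is the number of $w\neq(0,0,d)$. We show by induction on $d$, using only \eqref{dec}, that the corresponding $s_w$ are independent. Suppose $\sum\lambda_ws_w=0$, and apply the second component to a generator $y$ of $h_0^1$. The terms with $a\geq1$ vanish. By \eqref{dec}, all coordinates of $y$ are non-zero in a basis adapted to $h_1$ and $h_\infty$. So the vectors $e_1y$ for $w=(0,b,d-b)$, $b\geq1$, are independent, and $\lambda_w=0$ when $a=0$. The other $s_w$ induce $s_{(a-1,b,c)}$ on $L^d/h_0^1$. By induction only $w=(1,0,d-1)$ can remain, and this $s_w$ is non-zero.

The map $\gamma-p\alpha$ is onto $L^d$, since it sends $s_{(0,b,d-b)}$ to $\omega_b$. So $\dim\cH^0(h)=d(d+1)/2$, the number of the $v_{a,b}$. These are independent: for $a,c\geq1$, $s_{(a,b,c)}$ occurs only in $v_{a,b}$, and among the remaining vectors $s_{(b,d-b,0)}$ occurs only in $v_{0,b}$ for $1\leq b<d$.
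\end{proof}

\subsection{Transfers}

A \emph{domain} is a finite disjoint union of polydiscs $(\varpi\OO)^N$. A map from a domain to a lattice, or to another domain, is \emph{integral} if it is given on each polydisc by power series with coefficients in $\OO$. Congruences between integral maps are meant coefficientwise.

\begin{definition}
Let $\Omega$ be a domain of triples of flags, $\gM$ a lattice in $M_d(L)^2$, and $m,n\in L^\times$ with $|n|\leq|m|$. A transfer of type $(m,n)$ is a correspondence between pairs $(h,\xi)\in\Omega\times\varpi n\gM$ and pairs $(h',\xi')\in\Omega\times m\gM$, given by
$$h=K(h',\xi/n),\qquad\xi'=mS(h')+J(h',\xi/n)\,\xi .$$
Here $K,S,J$ are integral maps with values in $\Omega$, $\gM$, $\GL(\gM)$, and $K(\cdot,0)$ has an integral inverse.
\end{definition}

We call $mS$ the \emph{origin} of the transfer. Its \emph{linear part} is the automorphism $(h',\eta)\mapsto(K(h',0),J(h',0)^{-1}\eta)$ of $\Omega\times\gM$. The transfer is \emph{isomonodromic} if the following hold whenever $\xi\in\cH(h)$: we have $\xi'\in\cH(h')$; the two systems differ by a change of variables in $\GL_d(L(z))$; and their exponents differ by a constant, called the \emph{shift}. Taking $\xi=0$, we see that $mS(h')$ is then a rational element of $\cH(h')$ whose exponents are the shift.

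\begin{lemma}\label{compose}
Let $T_1,T_2$ be transfers of types $(m_1,n_1)$, $(m_2,n_2)$, with $\lambda=m_2/n_1\in\varpi\OO$. Then $T_1T_2$ (first $T_2$, then $T_1$) is a transfer of type $(m_1,n_2)$. Modulo $\lambda$, its linear part is the composite of the two linear parts. Its origin is
$$m_1S_1(h')+J_1\big(h',\lambda S_2(h'')\big)\,m_2S_2(h''),$$
where $h''$ is an integral function of $h'$. It is isomonodromic if $T_1$ and $T_2$ are.
\end{lemma}

\begin{proof}
Given $h'$ and $\xi=n_2\eta$, the intermediate pair $(h'',\xi'')$ must satisfy
$$\xi''=m_2S_2(h'')+n_2J_2(h'',\eta)\eta,\qquad h''=K_1(h',\xi''/n_1).$$
Here $\xi''/n_1$ is $\lambda$ times an integral function of $(h'',\eta)$. Iteration therefore gives a unique solution $h''(h',\eta)$, which is integral and congruent to $K_1(h',0)$ modulo $\lambda$.

Modulo the ideal generated by the coordinates of $(n_2/n_1)\eta$, the equation for $h''$ does not involve $\eta$. So $h''(h',\eta)-h''(h',0)$ lies in that ideal. It follows that $\xi''(h',\eta)-\xi''(h',0)=J'\xi$, with $J'$ integral and $J'\equiv J_2(h'',\eta)\bmod\lambda$. On $\lambda\gM$, the divided differences of $y\mapsto J_1(h',y)y$ are congruent to $J_1(h',0)$ modulo $\lambda$. Hence $\xi'(h',\eta)-\xi'(h',0)=J\xi$ with $J\equiv J_1(h',0)J_2(h'',\eta)\bmod\lambda$. With $K=K_2(h'',\eta)$, all the claims follow.
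\end{proof}

\subsection{Schlesinger transformations of $p$-power order}

Let $\Lambda$ be a lattice in $L^d$ and $\gM_\Lambda=\mathrm{End}(\Lambda)^2$. Triples of flags are the $\OO$-points of the cube of the flag scheme of $\Lambda$, so any union of residue classes is a domain. Let $\Omega_w$ be the set of $h$ such that \eqref{dec} holds and the $e_j$ preserve $\Lambda$. It is such a union, and the $e_j$ are integral on it. The point of the next statement is that it is uniform in $n$.

\begin{prop}\label{schles}
Let $n$ be a power of $p$. There is an isomonodromic transfer $T_{w,n}$ of type $(n,n)$ on $(\Omega_w,\gM_\Lambda)$ with origin $ns_w$. It satisfies $h'\equiv(h_0,h_1,\iota h_\infty)\bmod\varpi$, where $\iota=e_0+(-1)^ne_1+e_\infty$.
\end{prop}

\begin{proof}
Write $\xi=n\eta$. Let $(\eta)$ be the ideal generated by the coordinates of $\eta$, and let $I=p(\eta)+(\eta)^2$. Let $P_j$ be the polynomial of degree $\leq n$ which solves \eqref{rec} for $k\leq n$. We have $n/k\in\Z_p$ for $k\leq n$, and $n/k\in p\Z_p$ for $k<n$. So the coefficients of $P_j$ are integral in $\eta$, and
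$$P_j\equiv1-B_jx_j^n/n\pmod I .$$

For a polynomial matrix $M(z)$ of degree $\leq n$, put $M_0=M_1=M$ and $M_\infty=z^{-n}M$, and view $M_j$ as a polynomial in $x_j$. Consider the linear equations
\begin{equation}\label{pade}
M_jP_je_j\equiv x_j^ne_j\pmod{x_j^{n+1}},\qquad j=0,1,\infty.
\end{equation}
For $\eta=0$ they prescribe the three matrices $Me_j$ separately, so they form a square system with unit determinant. Its solution is $M^0=z^ne_0+(1-z)^ne_1+e_\infty$. Therefore \eqref{pade} has a unique solution for all $\eta$, and this solution is integral in $(h,\eta)$. Substitution shows that $M\equiv(1+U)M^0\bmod I$, where
$$nU=(1-e_0)Be_0+(1-e_1)Ae_1+(e_0+(-1)^ne_1)Be_\infty .$$

By \eqref{pade}, $Q_j(x_j)=M_jP_jx_j^{-ne_j}$ is a polynomial. Its constant term is $Q_j=M_j(0)(1-e_j)+e_j$. We have $Q_j\equiv1+U(1-e_j)\bmod I$ for $j=0,1$, and $Q_\infty\equiv\iota\bmod(\eta)$. Define $h_j'=Q_jh_j$ and
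\begin{align*}
A'&=Q_0\big(A-e_0A(1-e_0)+ne_0\big)Q_0^{-1}+e_0Ce_\infty,\\
B'&=Q_1\big(B-e_1B(1-e_1)+ne_1\big)Q_1^{-1}.
\end{align*}
Since $Q_je_j=e_j$, the triples $h$ and $h'$ have the same projectors. Modulo $nI$ we find
\begin{align*}
A'&\equiv ne_0+A-2e_0Ae_1,\\
B'&\equiv ne_1+B-2e_1Be_0-(1+(-1)^n)e_1Be_\infty .
\end{align*}
Thus $\xi'=ns_w(h')+J\xi$, where $J$ is integral and, at $\eta=0$, is congruent modulo $p$ to a change of signs of some blocks. At $\eta=0$ the map $h\mapsto h'$ is an involution. The formal inverse function theorem then expresses $h$ as an integral function of $(h',\eta)$. So we have a transfer.

Suppose now that $\xi\in\cH(h)$. The determinants $\det M_j$ vanish to orders $na,nb,nc$ at $0,1,\infty$. These add up to $nd$, so $M$ is invertible elsewhere, and the system satisfied by $MY$ is regular outside $0,1,\infty$. Near $j$ we have $M_jY=Q_j(x_j)x_j^{ne_j}P_j^{-1}Y$. The matrix of the equation for $P_j^{-1}Y$ is $A_j+O(x_j^{n+1})$, and $(1-e_j)A_je_j=0$. So the equation for $M_jY$ has a simple pole, with residue
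$$Q_j\big(e_jA_je_j+(1-e_j)A_j(1-e_j)+ne_j\big)Q_j^{-1}.$$
This residue preserves $h'_j$, and its ordered eigenvalues are those of $A_j$ plus those of $ne_j$. As $e_0Ce_\infty=0$, the system satisfied by $MY$ is $(A',B')$. Taking account of the factor $z^{-n}$ at $\infty$, the shift is $n(\omega_a,\omega_b,\omega_{a+b})$.
\end{proof}

\subsection{Transfers along $\cH^0$}

A single $T_{w,n}$ does not preserve the relation $\gamma=p\alpha$. We must compose three of them, and this requires a common lattice.

\begin{lemma}\label{commonlattice}
Let $h$ be generic and $1\leq a+b\leq d-1$. There is a lattice $\Lambda$ for which $h\in\Omega_{w_1}\cap\Omega_{w_2}\cap\Omega_{w_3}$.
\end{lemma}

\begin{proof}
We have three decompositions
$$V=P\oplus Q=P'\oplus Q'\oplus N'=Q''\oplus N,$$
with $P'\subset P$, $N'\subset N$, and $Q,Q',Q''$ totally ordered by inclusion. We show by induction on $\dim V$ that in any such situation the projectors preserve a lattice.

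Call a line \emph{common} if it lies in one summand of each decomposition. If there is a common line, the hypotheses pass to the quotient by it. Lift a stable lattice of the quotient and add a sufficiently large lattice in the line. The result is stable.

Suppose $V\neq0$ has no common line. If $Q=0$, then $N'=0$ and $Q'\cap Q''=0$. One of the last two decompositions is then trivial, like the first, and a common line exists. So $Q\neq0$, and symmetrically $Q''\neq0$. Hence $Q'=0$, which forces $P=P'$ and $N=N'$. Now $Q''\cap P=0$ and $Q\cap N=0$, while $\dim Q''=\dim P$ and $\dim Q=\dim N$. So all these dimensions agree, $Q=Q''$, and $Q$ is the graph of an isomorphism $f:P\to N$. Take $\Lambda_P\oplus f(\Lambda_P)$, for any lattice $\Lambda_P$ of $P$.
\end{proof}

\begin{prop}\label{blocks}
Let $h^*$ be generic, let $\gM$ be a lattice containing all the $v_{a,b}(h^*)$, and let $0\neq\delta\in\varpi\OO$. There are an arbitrarily small polydisc $\Omega\ni h^*$ of generic triples and an integer $\ell\geq1$ with the following properties, for every $v=v_{a,b}$.
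\begin{itemize}
\item[(i)] $v\equiv v(h^*)\bmod\delta$ on $\Omega$.
\item[(ii)] For every power $n$ of $p$ there is an isomonodromic transfer on $(\Omega,\gM)$, of type $(m,p^\ell n)$, with origin $mv$ and with $J\equiv1\bmod\delta$. Here $m$ is a non-empty sum of distinct integers $p^{3i}n$ with $0\leq3i<\ell$.
\end{itemize}
\end{prop}

\begin{proof}
For $v_{0,0}$ take $h'=h$ and $\xi'=\xi+nv_{0,0}$. For the other $v$, choose $\Lambda$ for $h^*$ by Lemma~\ref{commonlattice}, and let $\Omega_\Lambda=\Omega_{w_1}\cap\Omega_{w_2}\cap\Omega_{w_3}$.

Each $T_{w_i,n}$ preserves $\Omega_\Lambda$. Indeed $\iota$ preserves $\Lambda$ and $h_1$. For $w_1$ it also preserves $h_0$, and for $w_3$ it preserves $h_\infty$. For $w_2$, note that the condition defining $\Omega_{w_1}$ involves only $(h_0,h_1)$, and the one defining $\Omega_{w_3}$ only $(h_1,h_\infty)$.

Let $T(n)$ be $T_{w_1,n}T_{w_2,pn}T_{w_3,p^2n}$, followed by the subtraction of $(0,n)$. By Lemma~\ref{compose} it is an isomonodromic transfer of type $(n,p^2n)$ on $(\Omega_\Lambda,\gM_\Lambda)$. Its shift is $n$ times the exponents of $v$.

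Let $k$ be large, and let $g$ be a multiple of $3$ with $p^{g-2}\in\varpi^{2k}\OO$. The linear parts of $T(n),T(p^gn),T(p^{2g}n),\dots$ permute the finite set of points of $\Omega_\Lambda\times\gM_\Lambda$ with values in $(\OO/\varpi^{2k})[\tau]/(\tau^2)$. Two of the partial products of these permutations coincide. By Lemma~\ref{compose}, the linear part of some product
$$T=T(p^{gi}n)\,T(p^{g(i+1)}n)\cdots T(p^{gi'}n)$$
therefore acts trivially on this set, with $i\leq i'$ bounded independently of $n$. In particular $K(\cdot,0)$ fixes $h^*$, its differential there is $1$, and $J(h^*,0)=1$, all modulo $\varpi^{2k}$.

Let $m=p^{gi}n+\dots+p^{gi'}n$ and let $h\in\Omega_\Lambda$ be generic. The origin of $T$ at $h$ is a rational element of $\cH(h)$ with the same exponents as $mv(h)$. These exponents are constant on each graded piece of the partial flags in ($*$), and the residues are semisimple by Lemma~\ref{lattice}. So the two systems act by the same scalars on these graded pieces. By ($*$) the origin equals $mv(h)$.

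Finally fix a chart at $h^*$, the same for all $v$. Let $\Omega$ be the open ball of radius $|\varpi|^k$ about $h^*$, with coordinates divided by $\varpi^k$. The maps $K$ and $J$ are integral for $\Lambda$, and the changes of chart and of lattice depend on neither $k$ nor $n$. So in the new coordinates all coefficients of $K(\cdot,0)-\mathrm{id}$, of $J(\cdot,0)-1$ and of $v-v(h^*)$ are $O(|\varpi|^k)$. For $\ell$ large in terms of $k$, the same is true of the terms of $K$ and $J$ which involve $\xi/p^\ell n$. It remains to take $k$ large.
\end{proof}

\section{The space of systems with a Frobenius structure}\label{secZ}

\subsection{Diffuse sets}\label{secdiffuse}

\begin{definition}\label{defdiffuse}
A non-empty compact set $E\subset L^N$ is diffuse if there are integers $g,t_0\geq0$ such that, for all $x\in E$ and all integers $t\geq t_0$, the $\OO$-module generated by $(E-x)\cap\varpi^t\OO^N$ contains $\varpi^{t+g}\OO^N$.
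\end{definition}

Balls are diffuse. So are products of diffuse sets, and non-empty open and closed subsets of diffuse sets.

A map $f$ from a compact set $E\subset L^N$ to a Banach space is $C^1$ if it is given with a continuous family of linear maps $df_x$, $x\in E$, such that $f(y)-f(x)-df_x(y-x)=o(|y-x|)$ uniformly on $E\times E$. Suppose the target is $L^{N'}$ and all the $df_x$ are surjective.
\begin{itemize}
\item[(a)] If $E$ is diffuse, so is $f(E)$. This follows from compactness and Nakayama's lemma. In particular diffuseness makes sense in an analytic manifold.
\item[(b)] If $E$ has positive measure, so has $f(E)$. Indeed, one can locally add linear forms to $f$ so as to obtain a bi-Lipschitz map to $L^N$, and then apply Fubini's theorem.
\end{itemize}

Normalise the valuation by $\mathrm{val}(\varpi)=1$. Let $\nu_f(y,t)$ be the Gauss valuation of a rigid analytic function $f$ on the closed ball with centre $y$ and radius $|\varpi|^t$.

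\begin{lemma}\label{remez}
Let $E$ be diffuse. There is a constant $c_E$ with the following property. Let $x\in E$, let $t\geq t_0$ be an integer, and let $f\neq0$ be analytic on the ball with centre $x$ and radius $|\varpi|^{t-1}$. Then some $y\in E\cap(x+\varpi^t\OO^N)$ satisfies
$$\mathrm{val}\,f(y)\leq\nu_f(x,t)+c_E\big(\nu_f(x,t)-\nu_f(x,t-1)\big).$$
\end{lemma}

\begin{proof}
The function $\nu(y,\cdot)=\nu_f(y,\cdot)$ is concave and non-decreasing, with integer slopes. Its left slope $\mu(y,t)$ is the degree of the reduction of $f$ on the ball. Its right slope is the multiplicity of that reduction at the centre.

Fix an integer $s>g$ such that $\lambda=\frac N{N+1}\cdot\frac{s+g}{s-g}<1$. Choose $x_0=x,x_1,\dots,x_N\in E$ such that the $x_i-x$ span a lattice $\Lambda$ with $\varpi^{t+s+g}\OO^N\subset\Lambda\subset\varpi^{t+s}\OO^N$. Let $\nu'(y,u)$ be the Gauss valuation of $f$ on the polydisc defined by $y+\varpi^u\Lambda$. Then
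$$\nu(y,t+s+u)\leq\nu'(y,u)\leq\nu(y,t+s+g+u).$$
Let $m$ be the degree of the reduction of $f$ on $x+\Lambda$. Write this reduction as a form of degree $m$ in the barycentric coordinates of the $x_i$. Some variable occurs with exponent at least $m/(N+1)$. At the corresponding vertex $x_i$ the multiplicity is at most $Nm/(N+1)$. By concavity,
\begin{align*}
(s-g)\,\mu(x_i,t+2s)&\leq\nu'(x_i,s)-\nu'(x_i,0)\\
&\leq\tfrac N{N+1}\big(\nu'(x,0)-\nu'(x,-s)\big)\leq\tfrac N{N+1}(s+g)\,\mu(x,t).
\end{align*}
So $\mu(x_i,t+2s)\leq\lambda\mu(x,t)$. Also $\nu(x_i,t+2s)\leq\nu(x,t)+2s\mu(x,t)$. Repeat this until the slope is $0$. We reach a ball centred at some $y\in E$ on which $|f|$ is constant, and $\mathrm{val}\,f(y)\leq\nu(x,t)+2s\mu(x,t)/(1-\lambda)$. Finally $\mu(x,t)\leq\nu(x,t)-\nu(x,t-1)$.
\end{proof}

\subsection{Small divisors}

Let $0<c\leq1$. A system is \emph{$c$-moderate} if $A$ and $C$ each satisfy the following two conditions:
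\begin{itemize}
\item[--] it is diagonalised by some $U\in\GL_d(L)$ with $|U||U^{-1}|\leq1/c$;
\item[--] $|k-D|\geq ck^{-2}$ for every difference $D$ of two of its eigenvalues and every integer $k\geq1$ with $k\neq D$.
\end{itemize}
It is \emph{non-resonant} if no such $D$ is a positive integer. The non-resonant $c$-moderate systems form a closed set containing $0$. For these systems \eqref{rec} determines $P_0$ and $P_\infty$.

For a rational system, \eqref{rec} is solvable by Lemma~\ref{lattice}. One may multiply $P_j$ on the right by $1+Nx_j^k$ with $N\in\ker(k-\ad A_j)$, since $(1+Nx_j^k)x_j^{A_j}=x_j^{A_j}(1+N)$. We use this to normalise $P_j$ so that each $P_{j,k}$, $k\geq 1$, lies in the image of $k-\ad A_j$.

\begin{lemma}\label{smalldiv}
Fix $c$, a radius $r<1$ and $j\in\{0,\infty\}$. There is $\varepsilon>0$ such that the following hold for the $c$-moderate systems with $|\xi|\leq\varepsilon$ which are non-resonant or rational. The norm is the Gauss norm on $|x_j|\leq r$.
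\begin{itemize}
\item[(i)] $P_j$ converges on $|x_j|\leq r$, and $|P_j-1|=O(|\xi|)$.
\item[(ii)] $P_j$ is a $C^1$ function of the non-resonant $\xi$. Its differential at $0$ is $\xi\mapsto B_j\log(1-x_j)$.
\item[(iii)] If rational systems $\xi_i$ tend to a non-resonant $\xi$, then $P_j(\xi_i)\to P_j(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G_k$ be the inverse of $k-\ad A_j$ on its image, extended by $0$ on its kernel. Then $|G_k|\leq c^{-2}\max_{D\neq k}|k-D|^{-1}=O(k^2)$. By \eqref{rec}, $P_{j,k}$ is the sum over all chains $0<k_1<\dots<k_i=k$ of the terms $(-G_{k_i}B_j)\circ\cdots\circ(-G_{k_1}B_j)(1)$. Any partial product of these factors has norm at most
$$\pi_k=\prod_{i\leq k}\max(1,|\xi||G_i|).$$
For given $D$, at most $kp^{-u}+1$ positive integers $i\leq k$ with $i\neq D$ satisfy $|i-D|\leq p^{-u}$, and none does if $p^u>k^2/c$. Suppose $c^{-2}\varepsilon\leq p^{-e}$ with $e\geq1$. Summing over $u\geq e$ and over $D$ gives
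$$\log_p\pi_k\leq d^2\big(2kp^{-e}+\log_p(k^2/c)\big).$$

Fix $1<\lambda<1/r$. For $e$ large, $\pi_k^2$ times any fixed power of $k$ is $O(\lambda^k)$. Hence $|P_{j,k}|=O(|\xi|\lambda^k)$. This proves (i), and (iii) follows by dominated convergence.

On the compact set of non-resonant systems, $P_{j,k}$ is a rational function without poles. By the resolvent identity, each factor $G_iB_j$ has differential and Lipschitz constant $O(i^4)$. Telescoping the products, the differential and the Lipschitz constant of $P_{j,k}$ are $O(\lambda^k)$. So the sum $P_j$ is $C^1$. At $\xi=0$ the differential of $P_{j,k}$ is $-B_j/k$.
\end{proof}

\subsection{Limits of rational points}

Let $Z$ be the set of triples $\zeta=(\Phi,h_1,\xi)$, where $\Phi\in\GL_d(L)$, $h_1$ is a complete flag preserved by $B$, and
$$C=p\,\Phi A\Phi^{-1}.$$
Over the open set of $(\Phi,h_1)$ where $p\Ad\Phi-1$ is invertible, $B$ determines $A$. There $Z$ is a vector bundle whose fibre is the Borel algebra of $h_1$, so it is a manifold of dimension $2d^2$. Let $Z_c\subset Z$ be the closed set of non-resonant $c$-moderate points which are limits of rational $c$-moderate points of $Z$.

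Call $(\Phi,h_1)$ \emph{generic} if $p\Ad\Phi-1$ is invertible and $(\Phi^{-1}h_1,h_1,\Phi h_1)$ is a generic triple. For a generic triple $h$, let $f_i$ span $h_0^i\cap h_1^{d+1-i}$ and let $f_i'$ span $h_1^i\cap h_\infty^{d+1-i}$. Then $h=(\Phi^{-1}h_1,h_1,\Phi h_1)$ exactly when $\Phi(Lf_i)=Lf'_i$ for all $i$. So the generic pairs form a non-empty Zariski open set, which is dense for the $p$-adic topology.

\begin{prop}\label{limits}
Let $\cU$ be a neighbourhood of a generic pair $(\Phi^*,h_1^*)$. There is $c>0$ such that, for every $\varepsilon>0$, the set of $\zeta\in Z$ with $(\Phi,h_1)\in\cU$ and $|\xi|\leq\varepsilon$ contains:
\begin{itemize}
\item[(i)] a diffuse subset of $Z_c$;
\item[(ii)] a rational $c$-moderate point with $\beta_1>\dots>\beta_d$;
\item[(iii)] if $d=2$ and $L=\Qp$, a compact subset of $Z_c$ of positive measure.
\end{itemize}
\end{prop}

\begin{proof}
Let $h^*=((\Phi^*)^{-1}h_1^*,h_1^*,\Phi^*h_1^*)$. Apply Proposition~\ref{blocks} with $\delta$ small, and with $\Omega$ so small that the $f_i,f'_i$ vary by $O(\delta)$. The constants in $O(\delta)$ will not depend on $\delta$. Let $\cH^0$ be the vector bundle over $\Omega$ with fibres $\cH^0(h)$.

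\emph{Passing from $\cH^0$ to $Z$.} Consider the triples $(h,\xi,\Phi)$ such that $(h,\xi)\in\cH^0$, the $\alpha_i$ are distinct, $\Phi$ is near $\Phi^*$, and $C=p\Phi A\Phi^{-1}$. The last condition says that $\Phi$ sends the $\alpha_i$-eigenline of $A$ to the $\gamma_i$-eigenline of $C$ for each $i$. So this space is locally the product of $\cH^0$ and a ball of dimension $d$. Its map to $Z$ is a local isomorphism, since $h_0$ and $h_\infty$ are recovered as eigenflags.

If the eigenlines of $A$ and $C$ are within $O(\delta)$ of the $Lf_i$ and the $Lf'_i$, then $(h,\xi)$ has a lift with $\Phi=\Phi^*+O(\delta)$. The first condition of moderation then holds too. It is therefore enough to find the required sets in $\cH^0$, with this condition on the eigenlines.

\emph{Construction.} Let $v_1,v_2,\dots$ run periodically through the $v_{a,b}$, each period beginning with $v_{0,1},\dots,v_{0,d-1}$. Choose a multiple $\ell'$ of $3$ with $p^{\ell'-\ell}\in\delta\OO$, and a large integer $i_0$. Let $T_k$ and $m_k$ be given by Proposition~\ref{blocks} for $v=v_k$ and $n=p^{i_0+(k-1)\ell'}$.

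For a finite set $\Sigma=\{k_1<\dots<k_s\}$, let $\xi_\Sigma$ be the origin of $T_{k_1}\cdots T_{k_s}$, with $\xi_\emptyset=0$. Then $\xi_\Sigma(h)$ is rational and has the exponents of $\sum_{k\in\Sigma}m_kv_k$, so it lies in $\cH^0(h)$. By Lemma~\ref{compose}, for $k>\max\Sigma$,
\begin{equation}\label{step}
\xi_{\Sigma\cup\{k\}}\equiv\xi_\Sigma+m_kv_k(h^*)\pmod{\delta m_k}.
\end{equation}
Also $m_{k+1}\in\delta m_k\OO$. So $\xi_\Sigma$ is defined for infinite $\Sigma$ by passing to the limit, and $p^{-i_0}\xi_\Sigma$ is integral. Let $E$ be the set of all $(h,\xi_\Sigma(h))$, where $h\in\Omega$ and $\Sigma$ contains all the indices of the first, third, fifth, \dots\ periods. It is compact, and $|\xi|\leq\varepsilon$ on $E$ if $i_0$ is large.

\emph{$E$ is diffuse.} Trivialise $\cH^0$ by Lemma~\ref{basis}. By \eqref{step}, adding or removing an index $k$ of an even period changes $\xi_\Sigma(h)$ by $\pm m_k(v_k(h)+O(\delta))$. The valuation of $m_k$ differs from a linear function of $k$ by a bounded amount. So at each small scale these differences span a ball of comparable radius in the fibre. Since the $\xi_\Sigma$ are uniformly Lipschitz, moving $h$ supplies the remaining directions.

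\emph{Eigenlines.} Let $\Sigma$ be as in the definition of $E$, or a truncation $\Sigma\cap[1,k]$ of such a set with $k\geq d$. In the basis $(f_i)$, $A$ is upper triangular, and the first component of $v_{0,i}$ is $\mathrm{diag}(\omega_i)$. Let $i<d$. The first component of $\xi_{\{1,\dots,i-1\}}$ is semisimple, with all eigenvalues $0$ on $L^d/h_0^{i-1}$. So its $i$-th row vanishes. By \eqref{step}, the off-diagonal entries of the $i$-th row of $A$ are $O(\delta m_i)$, while $\alpha_i-\alpha_j=m_i(1+O(\delta))$ for $j>i$. Back substitution shows that the eigenlines of $A$ are within $O(\delta)$ of the $Lf_i$.

In the basis $(f'_i)$, $C$ is lower triangular, and it equals $p\,\mathrm{diag}(\omega_i)$ for $v_{0,i}$. The transposed argument applies to it.

\emph{Moderation.} For the same sets $\Sigma$, let $D=\alpha_i-\alpha_j$ with $i<j$. By \eqref{expv}, the base $p$ digits of $D$ are $0$ or $1$. They vanish below the place $i_0$ and at all places $\equiv i_0+2\bmod3$. Each index $k\in\Sigma$ with $v_k=v_{0,i}$ contributes a digit $1$. Choose $g\geq3$, independent of $i_0$, such that any $g$ consecutive places beyond $i_0$ contain all the places of some odd period.

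Let $k\geq1$ be an integer with $k\neq\pm D$ and $|k\mp D|=p^{-e}$, for one choice of sign. We claim that $k\geq p^{e-g}$. If $e\leq i_0+g$, this holds because $p^{\min(e,i_0)}$ divides $k$. Otherwise let $D_e\in[0,p^e)$ be congruent to $D$ modulo $p^e$. The zero digits give $p^e-D_e\geq p^{e-g}$. If there is a digit $1$ at one of the places $e-g,\dots,e-1$, then $k\geq\min(D_e,p^e-D_e)\geq p^{e-g}$. If not, then $\Sigma$ is finite and $D=D_e$, so $k\geq p^e-D_e$. This proves the claim.

Thus $|k\mp D|\geq p^{-g}/k$. The same bound follows for the differences $pD$ of eigenvalues of $C$, and it is clear for the difference $0$. For infinite $\Sigma$ we have $D\notin\Z$. So the points of $E$ are non-resonant, and they are limits of their rational truncations, all $c$-moderate with $c$ independent of $i_0$. This proves (i). By \eqref{expv} the truncations also give (ii).

\emph{The case $d=2$, $L=\Qp$.} We first recall a classical criterion. Suppose that the $A_j$ have integer eigenvalues, and that the three gaps between the larger and the smaller eigenvalue satisfy the strict triangle inequalities. Then the system is rational.

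To see this, embed the coefficients in $\mathbb C$. The three local monodromies are unipotent with product $1$, so they have a common fixed vector. This is a non-zero rational solution $y$. If the monodromy is non-trivial, it is non-trivial at two of the points at least. At those two the order of $y$ is the larger eigenvalue of $A_j$, and at the third it is at least the smaller one. The six eigenvalues have sum $0$. So the three orders have positive sum, which is impossible for a non-zero rational vector with no other poles.

By \eqref{expv}, $(\alpha_1,\alpha_2,\beta_1)$ are linear coordinates on $\cH^0(h)$, and $\beta_1+\beta_2=(p-1)(\alpha_1+\alpha_2)$. Consider the compact open set of $(h,\xi)\in\cH^0$ with $\xi\in p^{i_0}(v_{0,1}(h)+\delta\gM)$. Its points satisfy the condition on eigenlines. On it, $D=\alpha_1-\alpha_2$ ranges over a ball in $p^{i_0}\Z_p^\times$ whose measure is a constant times $p^{-i_0}$.

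Discard the points with $|k\mp D|<k^{-2}$ for some $k\geq1$ and some sign. Only multiples $k$ of $p^{i_0}$ matter, so the discarded values of $D$ have measure $O(p^{-2i_0})$. For $i_0$ large there remains a compact set of positive measure, consisting of non-resonant moderate points.

Take a point of this set. Let $D_e$ now be an integer of least archimedean absolute value $\|D_e\|$ congruent to $D$ modulo $p^e$. Then $\|D_e\|\to\infty$. Let $k\geq1$ with $k\neq\pm D_e$. Either $|k\mp D_e|=|k\mp D|$, or $k\equiv\pm D_e\bmod p^e$. In the second case $k\geq\|D_e\|$, so $|k\mp D_e|\geq1/(2k)$.

Choose integer triples tending to $(\alpha_1,\alpha_2,\beta_1)$, whose first two entries differ by $D_e$, and for which $\beta_1-\beta_2$ lies strictly between $(p-1)\|D_e\|$ and $(p+1)\|D_e\|$. This is possible because the length of that interval tends to infinity. The corresponding systems in $\cH^0(h)$ are uniformly moderate, and they are rational by the criterion. This proves (iii).
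\end{proof}

\section{The Galois representations attached to points of $Z$}\label{secgalois}

\subsection{Period rings}

We work on $\mathrm{Spa}(A_{\inf})\setminus\{p[p^\flat]=0\}$. Put $z=[p^\flat]/p$, and let $t=\log[\underline\epsilon]$ be Fontaine's period. Then
$$\varphi(z)=p^{p-1}z^p,\qquad\sigma(z)=[\underline\epsilon]^{c_\sigma}z\quad(\sigma\in G_\Qp),$$
where $c_\sigma\in\Z_p$ is the Kummer cocycle. Choose $s\in p^\Q$ with $1<s<p^{1-1/p}$, and put $r=p^{1-p}s^p<1$. Let $\BB,\BB_r,\BB_s$ be the Banach algebras of functions on $\{r\leq|z|\leq s\}$, $\{|z|=r\}$, $\{|z|=s\}$, tensored with $L$. Frobenius is an isomorphism $\BB_r\to\BB_s$, and gluing along it gives the Fargues--Fontaine curve. The elements $t$ and $1-z$ generate the same ideal of $\BB$, and the completion along this ideal is $B_{\rm dR}^+\otimes L$.

For a filtered $\varphi$-module $D=(L^d,\Phi,\mathrm{Fil})$, consider
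\begin{equation}\label{complex}
1-\Phi\varphi:\ \mathrm{Fil}^0(\BB[1/t]\otimes_LD)\longrightarrow\BB_s^d .
\end{equation}
We use two known facts.
\begin{itemize}
\item[(P1)] The kernel of \eqref{complex} is $V_{\rm cris}(D)$, and \eqref{complex} is onto if $D$ is admissible. Indeed \eqref{complex} computes the cohomology of the bundle on the curve attached to $D$, and this bundle is trivial for admissible $D$. See \cite[Chapters 8 and 10]{FF} and \cite[\S II.2]{FS}.
\item[(P2)] If $\dim_LV_{\rm cris}(D)=d$, then $V_{\rm cris}(D)$ is crystalline with filtered module $D$ \cite[Proposition 4.5]{CF}.
\end{itemize}

\subsection{The construction}

Fix a crystalline $\rho^*\in X(L)$. Write its filtered module as $(L^d,\Phi^*,\mathrm{Fil})$, where $\mathrm{Fil}^j$ is spanned by the basis vectors with $\kappa_i\geq j$, for integers $\kappa_1\geq\dots\geq\kappa_d$. Let $h_1^*$ be the standard flag and $\zeta^*=(\Phi^*,h_1^*,0)$.

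Let $\zeta=(\Phi,uh_1^*,\xi)$ be close to $\zeta^*$, with $u$ lower unipotent and $\xi$ as in Lemma~\ref{smalldiv}. Let $P_1$ be the polynomial in $1-z$ which solves \eqref{rec} up to degree $\kappa_1-\kappa_d$. It is analytic in $\xi$ near $0$, and invertible over $\BB$. View $P_0$ in $\GL_d(\BB_r)$ and $P_\infty$ in $\GL_d(\BB_s)$. Put
$$\Pi=P_1\,u\,(1-z)^{-\kappa},\qquad\Psi=P_\infty\,\Phi\,\varphi(P_0)^{-1},$$
$$V_\zeta=\{y\in\Pi\BB^d:\ y=\Psi\varphi(y)\text{ in }\BB_s^d\}.$$

By (P1), $V_{\zeta^*}$ has a basis whose matrix $\yy^*\in\GL_d(\BB[1/t])$ satisfies $\sigma(\yy^*)=\yy^*\rho^*(\sigma)$. By the Hahn--Banach theorem there is a continuous linear map $\mathrm{pr}:\BB_r^d\to L^d$ with $\mathrm{pr}(\yy^*)=1$. Consider
$$\BB^d\longrightarrow\BB_s^d\oplus L^d,\qquad y\longmapsto\big(\Pi y-\Psi\varphi(\Pi y),\ \mathrm{pr}(\Pi y)\big).$$
At $\zeta^*$ this is an isomorphism of Banach spaces, by (P1). It remains one for $\zeta$ close to $\zeta^*$, with inverse given by a Neumann series. So $V_\zeta$ has dimension $d$, and it has a unique basis $\yy_\zeta$ with $\mathrm{pr}(\yy_\zeta)=1$. Define
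\begin{equation}\label{defrho}
\rho_\zeta(\sigma)=\mathrm{pr}\big(P_0\exp(-c_\sigma tA)\,\sigma(P_0^{-1}\yy_\zeta)\big).
\end{equation}
This lies in the Banach space of continuous maps $G_\Qp\to M_d(L)$. It is an analytic function of $(\Phi,u,\xi,P_0,P_\infty)$ near $(\Phi^*,1,0,1,1)$, and $\rho_{\zeta^*}=\rho^*$.

\begin{prop}\label{galois}
There is a compact neighbourhood $\cU$ of $(\Phi^*,h_1^*)$, and for each $c$ an $\varepsilon>0$, such that the following hold for the $c$-moderate $\zeta\in Z$ above $\cU$ with $|\xi|\leq\varepsilon$ which are non-resonant or rational.
\begin{itemize}
\item[(i)] $\rho_\zeta=\rho_{(\Phi,h_1,0)}+O(|\xi|)$, and $\rho_\zeta$ is $C^1$ on the non-resonant points.
\item[(ii)] If $\zeta$ is rational, $\rho_\zeta$ is a crystalline point of $X(L)$, and the jumps of its filtration are the $\kappa_i+\beta_i$. If $\xi=0$, its filtered module is given by $\Phi$, $h_1$ and $\kappa$.
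\item[(iii)] If $\zeta\in Z_c$, then $\rho_\zeta\in\cC(L)$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) follows from Lemma~\ref{smalldiv}. Part (iii) follows from (ii) and Lemma~\ref{smalldiv}(iii).

Let $\zeta$ be rational, with solution $Y=P_0z^AY_0=P_\infty z^CY_\infty$. Put $x=1-z$. Since $B$ preserves $h_1$, it preserves the lattice $ux^{-\kappa}L[[x]]^d$, and so does any matrix which is $O(x^{\kappa_1-\kappa_d+1})$. By the choice of $P_1$, the lattice $Y^{-1}\Pi L[[x]]^d$ is therefore stable under $x\,d/dx$, with eigenvalues $-\kappa_i-\beta_i$ on its reduction modulo $x$. By Lemma~\ref{lattice} it comes from a filtration $\mathrm{Fil}'$ of $L^d$ with jumps $\kappa_i+\beta_i$. The matrix $Y^{-1}\Pi$ is invertible on the annulus away from $z=1$. Hence $Y^{-1}\Pi\BB^d$ is the source of \eqref{complex} for $\mathrm{Fil}'$.

The relation $C\Phi=p\Phi A$ gives $\Phi z^{pA}=z^C\Phi$. So
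$$\Psi\varphi(Y)=P_\infty\Phi\,z^{pA}p^{(p-1)A}Y_0=Y\Phi',\qquad\Phi'=Y_\infty^{-1}\Phi\,p^{(p-1)A}Y_0\in\GL_d(L).$$
By (P1), $Y^{-1}V_\zeta=V_{\rm cris}(L^d,\Phi',\mathrm{Fil}')$. It has dimension $d$, so it is crystalline by (P2). Transported to $V_\zeta$, its Galois action is $y\mapsto Y\sigma(Y^{-1}y)$. Over $\BB_r$ we have $Y\sigma(Y)^{-1}=P_0\exp(-c_\sigma tA)\sigma(P_0)^{-1}$, because the eigenvalues of $A$ are $p$-adically small integers. So \eqref{defrho} is the matrix of this action. Being close to $\rho^*$, it is a lift of $\rhob$.
\end{proof}

\subsection{The tangent map}

Call a crystalline point \emph{good} if it is regular and the pair formed by its Frobenius and its Hodge flag is generic. Suppose $\rho^*$ is good. Then $p^{\pm1}$ are not eigenvalues of $\Ad\Phi^*$, so $H^2(G_\Qp,\ad\rho^*)=0$ by local duality. Thus $X$ is smooth at $\rho^*$, with tangent space $Z^1(G_\Qp,\ad\rho^*)$, and
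$$\dim H^1(G_\Qp,\ad\rho^*)=d^2+d_0,\qquad\text{where } d_0=\dim\mathrm{End}(\rho^*).$$

\begin{prop}\label{tangent}
If $\rho^*$ is good, the differential of $\zeta\mapsto\rho_\zeta$ at $\zeta^*$ maps $T_{\zeta^*}Z$ into $T_{\rho^*}X$, and onto $H^1(G_\Qp,\ad\rho^*)$.
\end{prop}

\begin{proof}
The differential is computed by carrying out the construction over $L[\tau]/(\tau^2)$. Here $\xi=\tau(A,B)$ with $C\Phi^*=p\Phi^*A$, and $P_j=1+\tau B_j\log(1-x_j)$, truncated when $j=1$.

The element $(1-\sigma z)/(1-z)-1=z([\underline\epsilon]^{c_\sigma}-1)/(z-1)$ lies in $\BB$. It has norm $<1$ on both boundary circles, hence everywhere. So $\lambda_\sigma=\log\frac{1-\sigma z}{1-z}$ is a cocycle with values in $\BB$. Put
$$S_\sigma=1-\tau(c_\sigma tA+\lambda_\sigma B).$$
Over $\BB_r$ this equals $P_0(1-\tau c_\sigma tA)\sigma(P_0)^{-1}$. Over $\BB_s$ it equals $P_\infty(1-\tau c_\sigma tC)\sigma(P_\infty)^{-1}$. As $\varphi(t)=pt$, we get $S_\sigma\sigma(\Psi)=\Psi\varphi(S_\sigma)$. Moreover
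$$P_1^{-1}S_\sigma\sigma(P_1)\equiv1-\tau\lambda_\sigma B\pmod{(1-z)^{\kappa_1-\kappa_d+1}},$$
so $y\mapsto S_\sigma\sigma(y)$ preserves $\Pi\BB[\tau]^d$. This action therefore preserves $V_\zeta$, and \eqref{defrho} is its matrix. So $\rho_\zeta$ is a first order deformation of $\rho^*$.

Suppose its class in $H^1$ is zero. After a change of basis, $\yy_\zeta(\yy^*)^{-1}=1+\tau N$ is invariant for the twisted action. Then $c_\sigma tA+\lambda_\sigma B=(\sigma-1)N$, with $N\in M_d(B_{\rm dR}\otimes L)$. Now $c_\sigma t=(\sigma-1)\log z$ with $\log z\in B_{\rm dR}^+$. Write $1-z=tw$, with $w$ a unit of $B_{\rm dR}^+$ whose image in $\mathbb C_p$ is $\bar w$. The image of $\lambda_\sigma$ in $\mathbb C_p$ is $\log\chi(\sigma)+(\sigma-1)\log\bar w$, where $\chi$ is the cyclotomic character. By Tate's theorems, $H^1(G_\Qp,B_{\rm dR}^+)$ maps isomorphically to $H^1(G_\Qp,B_{\rm dR})$ and to $H^1(G_\Qp,\mathbb C_p)$, and $\log\chi$ is non-zero in the latter. Hence $B=0$, and so $A=0$.

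By (P2), the deformation of the filtered module given by $(\Phi,h_1)$ is then trivial. As $\rho^*$ is regular, our vector is tangent to the $\GL_d$-orbit of $(\Phi^*,h_1^*)$, which has dimension $d^2-d_0$. So the image in $H^1$ has dimension at least $2d^2-(d^2-d_0)=d^2+d_0$.
\end{proof}

\section{Proofs of Theorems A, B and C}

\subsection{First reductions, and proof of Theorem B}

\begin{lemma}\label{gooddense}
The good points are dense in $\cC(L)$.
\end{lemma}

\begin{proof}
Start from any crystalline $\rho^*$. By Proposition~\ref{galois} with $\xi=0$, we may move it slightly so that $(\Phi^*,h_1^*)$ is generic. Propositions~\ref{limits}(ii) and \ref{galois} then give regular crystalline points arbitrarily close to it. A further small move with $\xi=0$ makes such a point good.
\end{proof}

To prove Theorem B we may thus assume that $U$ is a neighbourhood of a good point $\rho^*$. Near $\rho^*$, finitely many matrix coefficients form a chart $\pi:X(L)\to L^{2d^2}$. This chart extends to a continuous linear map on all continuous functions $G_\Qp\to M_d(L)$. Consider
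$$(\zeta,g)\longmapsto\pi(g\rho_\zeta g^{-1}),$$
for $g$ in a small ball around $1$ in $\GL_d(L)$.

By Proposition~\ref{tangent}, its differential at $(\zeta^*,1)$ is surjective. The differential at the points with $\xi=0$ is continuous and does not depend on $c$. So we can shrink $\cU$ and the ball until it is surjective at all those points, and their images lie in $U$ and in the chart. Now take $c$ from Proposition~\ref{limits}. For $\varepsilon$ small, the differential remains surjective at all non-resonant $c$-moderate points above $\cU$ with $|\xi|\leq\varepsilon$.

Take the product of the ball with the set in Proposition~\ref{limits}(i), or with the set in (iii). By Proposition~\ref{galois}, for $\varepsilon$ small the corresponding $g\rho_\zeta g^{-1}$ lie in $U\cap\cC(L)$ and in the chart. By \S\ref{secdiffuse}, (a) and (b), they form a diffuse set, respectively a set of positive measure. \qed

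\subsection{Proof of Theorem A}

By \cite{BIP1}, $R_L$ is $\OO_L$-flat and equidimensional of dimension $2d^2+1$, and $R_L[1/p]$ is normal. In particular $R_L$ is reduced, and the components of $\operatorname{Spec}R_L[1/p]$ are disjoint.

Let $\mathfrak p$ be a minimal prime of $R_L$. By Theorem B there is a diffuse set $E\subset U\cap\cC(L)$ in the smooth locus of the corresponding component. Fix $x\in E$, and choose $2d^2$ elements $y_i\in R_L$ which vanish at $x$ and are local coordinates there. Fix a large integer $t$, so that the ball of radius $|\varpi|^{t-1}$ in these coordinates is an open subspace of $X_L$. Put $\nu(f)=\nu_f(x,t)$.

Then $\nu$ is a discrete valuation on $R_L/\mathfrak p$, centred at the maximal ideal. The residues of the $y_i/\varpi^t$ are algebraically independent, and their number is $\dim(R_L/\mathfrak p)-1$. So $\nu$ is divisorial. The theorem of Izumi and Rees \cite{Re,HS} states that a divisorial valuation centred at the maximal ideal of a complete noetherian local domain is at most a constant times the $\gm$-adic order.

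Let $f$ be as in Theorem A. By Lemma~\ref{gooddense} and continuity, $p^n$ divides $f(y)$ for all $y\in E$. Since $|f|\leq1$ on $X_L$, we have $\nu_f(x,t-1)\geq0$. If $f\notin\mathfrak p$, Lemma~\ref{remez} gives $n\leq(1+c_E)\nu(f)$. Hence $f\in\gm^{\lfloor\theta'n\rfloor}+\mathfrak p$, with $\theta'>0$ independent of $f$ and $n$. We take the same $\theta'$ for all $\mathfrak p$.

The Artin--Rees lemma, applied to $R_L\subset\prod_{\mathfrak p}R_L/\mathfrak p$, gives a constant $k$ such that $f\in\gm^{\lfloor\theta'n\rfloor-k}$ whenever this exponent is positive. Any sufficiently small $\theta>0$ then works.

By \cite[Theorem 1.1]{BIP2}, every geometric component of $X$ has a crystalline point. So a suitable $L$ exists.

Suppose finally that $\rhob$ is absolutely irreducible and $\rhob\not\simeq\rhob(1)$. Then $R$ is a power series ring, and we only need one crystalline point in $X(F)$. We use the induced lifts of \cite{Ch}. Let $K/\Qp$ be unramified of degree $d$. Over $\overline\F_p$, $\rhob$ is induced from a character of $G_K$. By class field theory this character has the form $p^ku\mapsto\bar\lambda^k\prod_\sigma\sigma(\bar u)^{b_\sigma}$, with $u\in\OO_K^\times$ and $\sigma\in\mathrm{Gal}(K/\Qp)$. Here $\bar\lambda\in\F_q$, because the element corresponding to $p$ acts in $\rhob$ by the scalar $\bar\lambda$.

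Choose $\lambda\in W$ lifting $\bar\lambda$. The character $p^ku\mapsto\lambda^k\prod_\sigma\sigma(u)^{b_\sigma}$ is crystalline, and so is its induction. The traces of the induction are $0$ or $\lambda^k\mathrm{Tr}_{K/\Qp}\big(\prod_\sigma\sigma(u)^{b_\sigma}\big)$, so they lie in $W$. By \cite{Ca}, a residually absolutely irreducible representation with traces in $W$ can be defined over $W$. This gives the required point. \qed

\medskip
The accumulation property follows in the same way. Let $V\subset X_L$ be a connected affinoid open set containing a crystalline $L$-point. A function on $V$ which vanishes at the crystalline points of $V(L)$ vanishes on a diffuse set, by Theorem B. It then vanishes on a ball by Lemma~\ref{remez}, hence on $V$ by normality.

\subsection{Proof of Theorem C}

We need two elementary lemmas.

\begin{lemma}\label{ode}
Let $a\in M_d(L)$ have an eigenvalue outside $\Qp$. There is $\delta>0$ with the following property. Let $\epsilon\in\Q_p^\times$, and let $\Theta$ be a matrix of analytic functions on a circle $|T|=\mathrm{const}$, with $|\Theta-\epsilon a|\leq\delta|\epsilon|$. Then the connection $T\,d/dT+\Theta$ has no basis of horizontal sections on that circle.
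\end{lemma}

\begin{proof}
Put $\partial=\epsilon^{-1}T\,d/dT$ and $\Theta'=\Theta/\epsilon$. If a constant matrix $N$ has no eigenvalue in $\Qp$, then $(y+N)^{-1}$ is bounded for $y\in\Qp$. Since $\partial$ acts on $T^k$ by $k/\epsilon\in\Qp$, the operator $\partial+N$ is invertible, with inverse bounded independently of $\epsilon$.

Write $a=a_1\oplus a_2$, where the eigenvalues of $a_2$ are in $\Qp$ and those of $a_1$ are not. The graph of a matrix $H$, from the first block to the second, is stable under $\partial+\Theta'$ if
$$\partial H+\Theta'_{22}H-H\Theta'_{11}+\Theta'_{21}-H\Theta'_{12}H=0.$$
The operator $H\mapsto a_2H-Ha_1$ has no eigenvalue in $\Qp$. So for $\delta$ small the contraction principle gives a solution $H=O(\delta)$. The connection on the graph is $\partial+a_1+O(\delta)$, which is injective. But a non-zero subconnection of a trivial connection has a non-zero horizontal section.
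\end{proof}

\begin{lemma}\label{linalg}
Let $d\geq2$, let $(\Phi,h_1)$ be generic, and let $\gb$ be the Borel algebra of $h_1$. There is $a\in M_d(L)$, with an eigenvalue outside $\Qp$, such that $b=p\Phi a\Phi^{-1}-a$ lies in $\gb$ and has all its eigenvalues in $\Qp$.
\end{lemma}

\begin{proof}
Let $\mathfrak a=(p\Ad\Phi-1)^{-1}\gb$. It has dimension $d(d+1)/2$. Choose a basis in which $\gb$ is upper triangular and $\Phi^{-1}\gb\Phi$ is lower triangular. Every diagonal matrix $(y_i)$ lies in $\mathfrak a$, and the corresponding $b$ has diagonal $(py_{d+1-i}-y_i)$. This is an invertible function of $(y_i)$, defined over $\Q$.

For $i\neq j$, exactly one of the elementary matrix $E_{ij}$ and its conjugate $\Phi E_{ij}\Phi^{-1}$ lies in $\gb$. So $E_{ij}\notin\mathfrak a$. If for each $i<j$ one of the forms $a_{ij},a_{ji}$ vanished on $\mathfrak a$, then by dimension $\mathfrak a$ would be spanned by elementary matrices, which is false. So some $a\in\mathfrak a$ has $a_{ij}a_{ji}\neq0$ with $i\neq j$. Adding a diagonal matrix, we may assume that $b$ has zero diagonal. We remain free to add any diagonal matrix $(y_k)$ over $\Qp$.

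Suppose that the $2\times2$ block at $(i,j)$ had its eigenvalues in $\Qp$ for all $y_i,y_j\in\Qp$. Its determinant shows that $a_{ii},a_{jj},a_{ij}a_{ji}\in\Qp$. Its discriminant shows that $y^2+4a_{ij}a_{ji}$ is a square for every $y\in\Qp$. Then $4a_{ij}a_{ji}$ is a non-zero square, and every sum of squares is a square. This is false, since every element of $\Qp$ is a sum of squares.

So we can choose $y_i,y_j$ such that the block has an eigenvalue outside $\Qp$. Let the other $y_k$ tend to infinity. Two eigenvalues of the full matrix tend to those of the block, which proves the lemma.
\end{proof}

By Lemma~\ref{gooddense}, it is enough to show that a good point $x^*=\rho^*$ is not interior to $\cC(L)$ in $X(L)_{\Z_p}$. Let $\Phi$ be its Frobenius and $\gb$ the Borel algebra of its Hodge flag. Let $V\subset X_L$ be a small closed ball around $x^*$.

By \cite{BC}, the universal representation over $V$ has a $(\varphi,\Gamma)$-module $\mathcal D$. It is defined on the product of $V$ with an annulus $r_0\leq|T|<1$, and its formation commutes with specialisation. The Lie algebra of $\Gamma$ gives a connection on $\mathcal D$, with simple poles at the zeros of $t=\log(1+T)$. We use the following facts from \cite{Be}.
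\begin{itemize}
\item[--] At a zero of $t$, the eigenvalues of the residue are the Sen weights, up to sign. The formal meromorphic connection there is trivial if and only if the representation is de Rham.
\item[--] For crystalline $x$, the space $D_{\rm cris}=\mathcal D_x[1/t]^\Gamma$ contains a basis of $\mathcal D_x[1/t]$. At a zero of $t$ for which $1+T$ has order $p^n$, the lattice $\mathcal D_x$ is given by the filtration $\varphi^n(\mathrm{Fil})$ of $D_{\rm cris}$.
\end{itemize}
These invariant vectors are defined on the whole annulus, whatever $x$ is. Indeed $\varphi$ is bijective on $D_{\rm cris}$, and its left inverse $\psi$ enlarges the annulus of definition as far as $r_0$.

Let $u\in T_{x^*}X$. Lift a basis of $D_{\rm cris}(\rho^*)$ to the first order deformation $\mathcal D_u[1/t]$. The connection becomes $d+\tau\omega$, where $\omega$ is a matrix of meromorphic forms, well defined up to exact forms. For $n$ large, let $a_n(u)$ be its residue along the open annulus $I_n$ lying between the zeros of $t$ of orders $p^n$ and $p^{n+1}$. Compatibility with $\varphi$ gives $\omega=\Phi\,\varphi^*(\omega)\,\Phi^{-1}$ up to exact forms. Since $\varphi:I_{n+1}\to I_n$ has degree $p$,
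$$a_{n+1}(u)=p\,\Phi\,a_n(u)\,\Phi^{-1}.$$

On the other hand, $a_{n+1}(u)-a_n(u)$ is the sum of the residues of $\omega$ at the zeros of order $p^{n+1}$. These residues are equal, as $\Gamma$ permutes the zeros transitively and fixes $D_{\rm cris}$. They preserve the flag $\Phi^{n+1}(\mathrm{Fil})$, because the connection has a simple pole in a local basis of $\mathcal D_u$. Fix $n$ and put $a(u)=\Phi^{-n-1}a_n(u)\Phi^{n+1}$. Then
$$b(u)=p\,\Phi\,a(u)\,\Phi^{-1}-a(u)\in\gb .$$
The Sen weights are distinct at $x^*$, so they are analytic near $x^*$. By the first fact above, their derivatives along $u$ are the diagonal entries of $b(u)$, multiplied by a fixed non-zero rational number.

By the same fact, $b(u)=0$ exactly when the class of $u$ lies in $H^1_g(G_\Qp,\ad\rho^*)$. Since $p$ is not an eigenvalue of $\Ad\Phi$, the formulas of \cite[\S3]{BK} give $H^1_g=H^1_f$, of dimension $d_0+d(d-1)/2$. So $u\mapsto b(u)$ is onto $\gb$. In particular we can take coordinates on $V$ which include the Sen weights.

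Choose $u$ such that $a(u)$ is as in Lemma~\ref{linalg}. In our coordinates, $x^*+\epsilon u$ lies in $X(L)_{\Z_p}$ for all small $\epsilon\in\Q_p^\times$. We show that it is not in $\cC(L)$.

Let $I\subset I_n$ be a closed annulus of positive width. After shrinking $V$, the horizontal basis at $x^*$ lifts to a basis of $\mathcal D$ on $V\times I$. The connection is then $T\,d/dT+\Theta(x)$, with $\Theta$ analytic and $\Theta(x^*)=0$. For a tangent vector $u'$, write $d\Theta(u')=\sum_k\Theta_kT^k$, so that $\Theta_0=a_n(u')$. At the point $x^*+\epsilon u'$, change basis by $1-\epsilon\sum_{k\neq0}\Theta_kT^k/k$ on a fixed interior circle of $I$. The matrix of the connection becomes $\epsilon a_n(u')+O(\epsilon^2)$, uniformly for bounded $u'$.

By Lemma~\ref{ode}, this connection is non-trivial for all $u'$ near $u$ and all small $\epsilon\in\Q_p^\times$. So a whole neighbourhood of $x^*+\epsilon u$ contains no crystalline point. \qed

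\subsection{Two questions}

We have not determined whether $\cC(\Qp)$ can have positive measure when $d\geq3$. The proof of Proposition~\ref{limits}(iii) uses the fact that in rank two the exponents alone can force trivial monodromy. We have also treated only the base field $\Qp$. Does Theorem A hold for every finite extension of $\Qp$?

\end{document}
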